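\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bw}{\operatorname{bw}}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title{Branch-width of graphs with an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a fixed graph, and let $G$ be a graph with no minor isomorphic
to $H$. We prove that the branch-width of $G$, and a branch-decomposition
attaining it, can be found in polynomial time. This extends the theorem of
Seymour and Thomas from planar graphs to every proper minor-closed class.
The main step shows that the tangle axioms need only be tested on an
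explicit family of polynomially many separations. It follows that on
graphs with no subdivision of $H$, branch-width is computable in polynomial
time if $H$ has maximum degree at most three; it is NP-hard otherwise.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a graph or hypergraph with edge-set $E$. The {\em order}
$\lambda(X)$ of a set $X\subseteq E$ is the number of vertices that are
incident with $X$ and with $E-X$. A {\em branch-decomposition} of $G$ is a
tree with all degrees one or three whose leaves are the members of $E$.
Deleting an edge or an internal vertex of the tree divides $E$ into two or
three sets, which are said to be {\em displayed}. The {\em width} of the
decomposition is the largest order of a displayed set. The
{\em branch-width} $\bw(G)$ is the least possible width, or zero if
$|E|\le1$. Our aim is to determine this parameter exactly when $G$ excludes
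a fixed minor.

Seymour and Thomas~\cite{ST} proved that branch-width is NP-hard in general
and computable in polynomial time for planar graphs. Their algorithm rests
on antipodalities, which are lower bound certificates of polynomial size.
Inkmann and Thomas~\cite{IT} used these certificates to construct
minor-minimal planar graphs of every even branch-width. The method depends
on the sphere, and the obstacles on other surfaces are discussed
in~\cite{Ink}. Thilikos and Wiederrecht~\cite{TW} observe that an exact
algorithm for graphs excluding a singly-crossing minor is implicit
in~\cite{DHNRT}, and report that none was known for minor-closed extensions
of planarity beyond these. They approximate branch-width within an additive
constant when both a toroidal and a projective planar graph are excluded.
For an arbitrary excluded minor there are constant-factor approximations,
due to Feige, Hajiaghayi and Lee~\cite{FHL} and, with a factor independent
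of the minor, to Marx, Pilipczuk and W\c{e}grzycki~\cite{MPW}. We prove
that an exact algorithm always exists.

\begin{thm}\label{main}
For every graph $H$ there is a deterministic polynomial-time algorithm
that, given a graph $G$ with at least two edges and no $H$ minor, finds a
branch-decomposition of $G$ of minimum width.
\end{thm}

The role of antipodalities is taken by the following certificates. A
{\em $k$-family} is a family $\F$ of subsets of $E$ of order at most $k$
that contains $\emptyset$ and all singletons and is closed under
complements. A {\em tangle of $\F$} is a subfamily $\T$ that contains all
singletons, contains one of $X$ and $E-X$ for every $X\in\F$, and has no
three members, distinct or not, with union $E$. When $\F$ consists of all
sets of order at most $k$, Robertson and Seymour~\cite{GM10} proved that
$\F$ has a tangle if and only if $\bw(G)>k$. That family may be
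exponentially large.

\begin{thm}\label{family}
For every graph $H$ there are an integer $k_0$ and a polynomial-time
algorithm that, given a graph $G$ with no $H$ minor and an integer
$k\ge k_0$, lists a $k$-family $\F$ such that $\bw(G)>k$ if and only if
$\F$ has a tangle.
\end{thm}

Here is the idea. The structure theorem of~\cite{GM16} reduces the problem
to hypergraphs that are nearly embedded in a surface. The chief difficulty
is caused by the apex vertices. They change an order by only a constant,
but to decide whether one of them counts we must know on which side each of
its edges lies. Thus a separating curve cannot simply be replaced by a
shortest one. We cut boundaries into a bounded number of parts, and replace
each part by one from a list of polynomial length. The result describes an
integer function on $E$ rather than a set. Either it is again a set and
treats the apices correctly, or its boundary is spread over several level
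sets. If it is spread widely enough, then every level set can afford all
the apices. The cases in between are excluded by a polynomial of bounded
degree, and the list is chosen so that this polynomial stays non-zero.

Several ingredients have precedents. Lemma~\ref{frugal} follows the
improvement arguments of Bellenbaum and Diestel~\cite{BD} and of Fomin and
Korhonen~\cite{FK}. Sorting cuts on a surface by homology is familiar
from~\cite{CEN}. Lemma~\ref{represent} is an instance of the linear algebra
method for representative families~\cite{BCKN,FLPS}, and the functional
that we attach to a tangle resembles the quasi-states of Aarnes~\cite{Aar}.
Section~\ref{sec:upper} uses the uncrossing technique of~\cite{GM10} and
adapts the way in which Korhonen and Oum~\cite{KO} split along titanic sets.

In Section~\ref{sec:frugal} we show that some optimal branch-decomposition
has boundaries of a simple shape, and in Section~\ref{sec:forms} we encode
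those boundaries linearly. Theorem~\ref{family} is proved in
Section~\ref{sec:lower} and Theorem~\ref{main} in Section~\ref{sec:upper}.
Section~\ref{sec:top} treats topological minors. Throughout we use that
$\lambda(X)=\lambda(E-X)$ and that
\begin{align}
\lambda(X\cap Y)+\lambda(X\cup Y)&\le\lambda(X)+\lambda(Y),\label{sub}\\
\lambda(X-Y)+\lambda(Y-X)&\le\lambda(X)+\lambda(Y).\label{posi}
\end{align}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Frugal branch-decompositions}\label{sec:frugal}

List the orders of the edges of a branch-decomposition from largest to
smallest, the order of an edge being that of the two sets it displays. The
decomposition is {\em frugal} if this list is lexicographically least among
all branch-decompositions of the hypergraph. A frugal decomposition has
minimum width.

\begin{lemma}\label{frugal}
Let $X_1,\dots,X_m$, where $m\in\{2,3\}$, be displayed by an edge or a
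vertex of a frugal branch-decomposition $T$. Divide each $X_i$ into two
possibly empty parts, and let $T'$ be a tree with all degrees one or three
whose leaves are the $2m$ parts. Then some edge of $T'$ displays a set of
order at least $\max_i\lambda(X_i)$.
\end{lemma}

\begin{proof}
Call a set {\em old} if it is displayed by $T$ and contained in some $X_i$,
and {\em split} if it meets both parts of that $X_i$. Choose a
counterexample with as few split old sets as possible. Let $Y\subseteq X_i$
be a split old set and $W$ a part of $X_i$. We claim that
$\lambda(Y\cap W)<\lambda(Y)$. If not, move all of $Y$ into $W$. An edge of
$T'$ affected by this displays a set $U$ with $U\cap Y=W\cap Y$, which
becomes $U\cup Y$, and $\lambda(U\cup Y)\le\lambda(U)$ by~\eqref{sub}. Any
two old sets are nested or disjoint, so fewer of them are now split. This
proves the claim.

At each leaf $W\subseteq X_i$ of $T'$ attach a copy of the branch of $T$
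that carries $X_i$, keeping only the leaves in $W$. Prune the tree and
suppress vertices of degree two. Every edge of the resulting
branch-decomposition displays a set displayed by $T'$, an unsplit old set,
or a set $Y\cap W$ as in the claim. An $X_i$ of largest order is split, so
the largest order $\mu$ of a split old set is at least
$\max_i\lambda(X_i)$. Hence the new edges of order at least $\mu$
correspond to distinct edges of $T$ with unsplit old sets, and an edge of
order $\mu$ has been lost. This contradicts frugality.
\end{proof}

We now describe the hypergraphs to which the problem will be reduced.
A {\em $b$-layout} of a hypergraph $\Gamma$ with edge-set $E$ consists of
at most $b$ vertices called {\em apices}, a surface $\Sigma$ of Euler genus
at most $b$, an identification of some non-apex vertices (the
{\em surface vertices}) with distinct points of $\Sigma$, and a partition
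of $E$ into possibly empty {\em blocks}. Each block has at most $b$ edges,
with at most $b$ ends in total, and the following hold.
\begin{itemize}
\item[(L1)] One block is {\em loose}, and all its ends are apices. There is
at least one other edge. Each other edge has a non-apex end, and these
edges form a connected hypergraph after the apices are deleted.
\item[(L2)] Some blocks are {\em flaps}. A flap is connected after the
apices are deleted. One, two or three of its ends are surface vertices, and
they lie on the boundary of a closed disk assigned to the flap. Its other
non-apex ends are incident with no edge outside the flap.
\item[(L3)] The remaining blocks form at most $b$ sequences called
{\em vortices}. A vortex $Z_1,\dots,Z_m$ has $m\ge3$ and is assigned a
closed disk, with distinct surface vertices $u_1,\dots,u_m$ (its
{\em rim vertices}) in order on the boundary. It has {\em bags}
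$\beta_1,\dots,\beta_m$ of at most $b$ non-apex vertices, where $\beta_i$
contains $u_i$ and the non-apex ends of $Z_i$, and the bags containing any
one vertex are consecutive. A vertex in these bags other than
$u_1,\dots,u_m$ is not a surface vertex, and belongs to no edge or bag
outside the vortex.
\item[(L4)] The disks contain no further surface vertices and meet only in
surface vertices. The disks of the vortices are pairwise disjoint.
\end{itemize}

Until the end of Section~\ref{sec:forms} we fix $\Gamma$ and a $b$-layout.
The words ``constant'' and ``bounded'', and the $O$ notation, allow
dependence on $b$ only. Let $\partial X$ be the set of non-apex vertices
incident with both $X$ and $E-X$. Thus
$|\partial X|\le\lambda(X)\le|\partial X|+b$.

Let $I$ be the bipartite incidence graph whose nodes are the edges in
flaps, their non-apex ends, and the surface vertices. If a vertex of
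$\Gamma$ is a node of $I$ and not a rim vertex, then all its edges are
nodes of $I$. Let $J$ be obtained from $I$ by adding, for each vortex,
nodes $y_1,\dots,y_{m-1}$ with $y_i$ adjacent to $u_i$ and $u_{i+1}$, and a
{\em center} adjacent to every $u_i$ and $y_i$.

\begin{lemma}\label{sparse}
Every simple minor of $J$ on $N$ nodes has $O(N)$ edges. If
$P_1,\dots,P_N$ are disjoint connected subgraphs of $J$, then only $O(N)$
other nodes have neighbors in three of them.
\end{lemma}

\begin{proof}
Each flap contributes at most $2b$ nodes other than surface vertices; call
them its inner nodes. Replace them by one new node, and make this node and
the surface vertices of the flap pairwise adjacent. The resulting graph
$J'$ embeds in $\Sigma$, and so has no $K_{3,2b+3}$ minor. Consider a
$K_{3,t}$ minor of $J$ with $t>2b+3$. None of its three branch sets of
degree $t$ consists of inner nodes. The branch sets that do not consist of
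inner nodes give connected sets in $J'$ and keep their adjacencies. A flap
contains at most $2b$ of the other branch sets, and one of those can be
replaced by the new node. Hence $t\le2b(2b+2)$. So $J$ has no $K_{3,t}$
minor for some constant $t$. Its simple minors therefore have bounded
degeneracy, and hence linearly many edges and triangles.

For the second assertion contract each $P_j$ to a node and examine the
nodes in question in turn. If one is adjacent to two of the $P_j$ that are
not yet adjacent, contract it into one of them. This happens $O(N)$ times.
Each remaining node is adjacent to all of a triangle in the resulting minor
on $P_1,\dots,P_N$, and each triangle serves fewer than $t$ such nodes.
\end{proof}

We need the following theorem of Ding, Seymour and Winkler~\cite{DSW}.

\begin{thm}\label{dsw}
For all $s$ there is $s'$ such that every finite family of non-empty sets
has $s$ pairwise disjoint members, or has $s$ members every two of which
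share an element lying in none of the other $s-2$, or can be met by a set
of at most $s'$ elements.
\end{thm}

An {\em $X$-region} is a component of $I\setminus\partial X$. It is
{\em rooted} if it contains a rim vertex.

\begin{lemma}\label{special}
Let $X$ be displayed by a frugal branch-decomposition of $\Gamma$. Then a
bounded number of $X$-regions can be designated {\em special} so that every
vertex of $\partial X\cap V(I)$ is a rim vertex or has a neighbor in a
special or rooted $X$-region.
\end{lemma}

\begin{proof}
Consider the vertices of $\partial X\cap V(I)$ that are not rim vertices
and have no neighbor in a rooted region. Apply Theorem~\ref{dsw} to their
sets of adjacent regions, with $s$ a large constant. The third outcome is
what we want, and the second gives a $K_s$ minor of $J$, contrary to
Lemma~\ref{sparse}. The first gives two sets $D_1,D_2$ of $b+1$ such
vertices with no region adjacent to both. Let $U$ be the set of edges in
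the regions adjacent to $D_1$. These regions are not rooted, and so
$\partial U\subseteq\partial X$. All edges at $D_1$ are in $U$ and no edge
at $D_2$ is. Thus, if $Y$ is any of $U$, $X\cap U$, $X-U$, $U-X$ and
$E-(X\cup U)$, then $\partial Y$ is a subset of $\partial X$ that avoids
$D_1$ or $D_2$. Hence $\lambda(Y)<\lambda(X)$, contrary to
Lemma~\ref{frugal} with $m=2$.
\end{proof}

For the rest of this section let $X_1,X_2,X_3$ be displayed by a vertex of
a frugal branch-decomposition of $\Gamma$. The edges of $X_i$ have
{\em color} $i$. Put $S=\partial X_1\cup\partial X_2\cup\partial X_3$. The
{\em distance} between two nodes of $I$ is the least number of vertices of
$S$ on a path of $I$ joining them, ends included. For $W\subseteq X_i$, a
vertex of $\partial X_i$ is {\em private} for $W$ if it is not incident
with $X_i-W$. We call $W$ a {\em $(p,q)$-piece} of $X_i$ if it has at least
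$p$ private vertices, and at most $q$ non-apex vertices are incident with
both $W$ and $X_i-W$.

\begin{lemma}\label{recolor}
If $p\ge7(3q+b)$, then one of $X_1,X_2,X_3$ does not have $60$ disjoint
$(p,q)$-pieces.
\end{lemma}

\begin{proof}
Suppose that all three do. For each $i$ choose one of the $60$ pieces
$W_i$ independently at random, and let $\Pi_i$ be its set of private
vertices. Disjoint pieces of one color have disjoint sets of private
vertices. So, given $W_l$, at most nine choices of $W_i$ have
$|\Pi_i\cap\Pi_l|>|\Pi_l|/10$. Since $6\cdot9<60$, we may fix the pieces so
that $|\Pi_i\cap\Pi_l|\le|\Pi_l|/10$ whenever $i\ne l$.

Let $\operatorname{col}(v)$ be the set of colors at $v$. For each $i$ name
the other two colors $l$ and $j$ so that at least as many $v\in\Pi_i$ have
$\operatorname{col}(v)=\{i,l\}$ as have $\operatorname{col}(v)=\{i,j\}$,
and put $\phi(i)=l$. Now fix $l$ and $\Lambda\subseteq\phi^{-1}(l)$, and let
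\[
Y=(X_l-W_l)\cup\bigcup_{i\in\Lambda}W_i.
\]
For $i\in\Lambda$ let $\gamma_i$ be $0$ outside $\Pi_i$ and $1$ on
$\Pi_i\cap\Pi_l$. For $v\in\Pi_i-\Pi_l$ let $\gamma_i(v)$ be $-1$, $1$ or
$0$ according as $\operatorname{col}(v)$ is $\{i,l\}$, $\{i,j\}$ or
$\{1,2,3\}$. Then
$\sum_v\gamma_i(v)\le2|\Pi_i\cap\Pi_l|\le|\Pi_l|/5$. Apart from at most
$3q+b$ exceptions, a vertex $v$ is not an apex and is not incident with
both $W_i$ and $X_i-W_i$ for any $i$. For such $v$ we have, with brackets
denoting indicators,
\[
[v\in\partial Y]\le[v\in\partial X_l]-[v\in\Pi_l]
 +\sum_{i\in\Lambda}\gamma_i(v).
\]
Indeed, both sides vanish if $v\notin S$. If $v\in\Pi_l$ or
$v\in S-\partial X_l$, then the right side counts the $i\in\Lambda$ with
$v\in\Pi_i$, and if there are none, then no edge at $v$ is in $Y$. If
$v\in\partial X_l-\Pi_l$, then the right side is $1$, unless some
$\gamma_i(v)=-1$, in which case it is $0$ and all edges at $v$ are in $Y$.
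Summing gives
\[
\lambda(Y)\le\lambda(X_l)-\tfrac35|\Pi_l|+4(3q+b)<\lambda(X_l).
\]
Also $\lambda(W_l)\le|\partial X_l|-p+q+b<\lambda(X_l)$, because $W_l$
avoids the private vertices of another piece. Form a tree with three
branches, where branch $l$ starts with $X_l-W_l$ and receives the $W_i$
with $\phi(i)=l$ one at a time. This tree contradicts Lemma~\ref{frugal}.
\end{proof}

\begin{lemma}\label{pieces}
There is a constant $q$ such that the following holds for every $p\ge1$ and
$X\in\{X_1,X_2,X_3\}$. If $X$ does not have $60$ disjoint $(p,q)$-pieces,
then there is a set of nodes of $I$, of size bounded in terms of $b$ and
$p$, such that every vertex of $\partial X\cap V(I)$ is within distance
$4p$ of that set or of a rim vertex.
\end{lemma}

\begin{proof}
Choose a node in each special $X$-region, and call these nodes and the rim
vertices {\em anchors}. Let $v_1,\dots,v_N$ be a maximal set of vertices of
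$\partial X\cap V(I)$ at distance more than $4p$ from each other and from
the anchors. It suffices to find $60$ pieces when $N$ is large in terms of
$b$ and $p$.

Let $I_X$ be the subgraph of $I$ formed by the edges in $X$ and their ends.
Every vertex of $S$ in $I_X$ is in $\partial X$. An $X$-region is either
contained in $I_X$ or disjoint from it; in the second case call it
{\em outer}. A vertex of $\partial X\cap V(I)$ is {\em exposed} if it is a
rim vertex or has a neighbor in a special or rooted outer region. By
Lemma~\ref{special}, one that is not exposed is at distance $1$ from an
anchor.

If the component of $I_X$ containing $v_j$ has fewer than $p$ vertices of
$\partial X$, then it contains no rim vertex and no other $v_i$, and its
edges form a $(1,0)$-piece. If this happens for $60p$ indices, we take
unions of $p$ such pieces at a time. So after discarding indices we may
assume that it never happens. Starting from $v_j$ we can then grow a set
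$D_j$ of $p$ vertices of $\partial X$ which, together with the adjacent
regions in $I_X$, forms a connected subgraph $P_j$. The nodes of $P_j$ and
their neighbors in $I_X$ are within distance $p+1$ of $v_j$. Hence the
$P_j$ are pairwise disjoint and non-adjacent, they contain no rim vertices,
and all their neighbors in $I_X$ are exposed.

Let $R$ be a minimal set of exposed vertices outside the $P_j$ such that
the $P_j$ lie in $N$ different components of $I_X\setminus R$. Each vertex
of $R$ has neighbors in two of these components. It also has a neighbor in
an unrooted special outer region, or in a component of the subgraph of $J$
induced by the centers and the rooted outer regions. These last subgraphs
are bounded in number, and are disjoint from each other and from $I_X$.
Thus $|R|=O(N)$ by Lemma~\ref{sparse}.

Let $J_X$ be obtained from $I_X$ by adding the path $u_1y_1u_2\cdots u_m$
of each vortex. Let $R'$ be a minimal set of nodes $y_i$ such that the
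$P_j$ lie in different components $P_j^*$ of $J_X\setminus(R\cup R')$. Each
node of $R'$ is adjacent to two of the $P_j^*$ and to a center, so
$|R'|=O(N)$. By the first part of Lemma~\ref{sparse} there is a constant
$c$, independent of $p$, such that at least half of the $P_j^*$ have at
most $c$ neighbors in $R\cup R'$.

For each such $j$ let $W_j$ consist of the edges of $\Gamma$ that are nodes
of $P_j^*$, together with $X\cap Z_i$ for all vortex blocks $Z_i$ with
$u_i\in V(P_j^*)$. The sets $W_j$ are disjoint, and the vertices of $D_j$
are private for $W_j$. Call an index $i$ of a vortex a {\em switch} if
exactly one of $u_i,u_{i+1}$ is in $P_j^*$. In that case one of
$u_i,y_i,u_{i+1}$ is a neighbor of $P_j^*$ in $R\cup R'$, so there are at
most $2c$ switches. Let $v$ be a non-apex vertex that is not a neighbor of
$P_j^*$ in $R$ and lies in no bag $\beta_i$ with $i$ a switch. Then $W_j$
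contains all or none of the flap edges of $X$ at $v$, and all or none of
the vortex edges of $X$ at $v$. If $v$ has edges of both kinds, then it is
a rim vertex, and both alternatives are decided by whether $v$ is in
$P_j^*$. So $v$ is not incident with both $W_j$ and $X-W_j$. Hence $W_j$ is
a $(p,q)$-piece for $q=c(2b+1)$.
\end{proof}

\begin{thm}\label{dominate}
There is a bounded set of nodes of $I$ such that every vertex of
$S\cap V(I)$ is within bounded distance of that set or of a rim vertex.
\end{thm}

\begin{proof}
By Lemmas~\ref{recolor} and~\ref{pieces} we may assume that there is such a
set for $\partial X_3$. Add to it a node from each special $X_1$-region.
Let $v\in S\cap V(I)$ be neither in $\partial X_3$ nor a rim vertex. Then
$v\in\partial X_1$, and by Lemma~\ref{special} there is a path from $v$
through an $X_1$-region to an added node or a rim vertex. The first vertex
of $S$ after $v$ on this path, if there is one, is not in $\partial X_1$,
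and so is in $\partial X_3$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Forms}\label{sec:forms}

In this section we represent a subset of $E$ by a vector that can be cut
into parts. Fix an edge $e_0$ outside the loose block. We first construct a
graph $M$ of maximum degree three in $\Sigma$. Draw a small cycle $C_v$
around each surface vertex $v$. For each disk $\Delta$ containing $v$ put a
vertex $z(v,\Delta)$ in $\Delta$, and join it to its own vertex of $C_v$ by
an edge, called a {\em stem at $v$}. In the disk of a flap join the
vertices $z(v,\Delta)$ pairwise, and call one of them the {\em hub}. In the
disk of a vortex join $z(u_1,\Delta),\dots,z(u_m,\Delta)$ into a
{\em vortex cycle}.

For $e\in E$ let $z(e)$ be the hub of its flap, or $z(u_i,\Delta)$ if $e$
is in the block $Z_i$ of the vortex with disk $\Delta$, or $z(e_0)$ if $e$
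is loose. Let $V$ be the set of non-apex vertices of $\Gamma$ that are
incident with an edge. For $v\in V$ let $M_v$ be the union of those of the
following that exist: $C_v$ and the stems at $v$; the hub of each flap with
end $v$, and the edge from $z(v,\Delta)$ to that hub; and the path through
the vertices $z(u_i,\Delta)$ with $v\in\beta_i$. Then $M_v$ is connected
and contains $z(e)$ for every edge $e$ at $v$. Every vertex of $M$ is in at
most $b$ of the $M_v$. Fix a vertex $z_v$ of each $M_v$. By (L1) one
component of $M$ contains all the $M_v$. We discard the others, and cap the
facial walks of $M$ with disks, which does not increase the Euler genus.
Each remaining $C_v$ and vortex cycle bounds a face.

The vertices and edges of $M$ are called {\em sites}. A {\em form} $\omega$
is an integer vector with the following coordinates:
\begin{itemize}
\item $\omega(zz')=-\omega(z'z)$ for each edge $zz'$ of $M$, located at
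that edge;
\item $\omega(e)$ for each $e\in E$, located at $z(e)$;
\item $\omega^-(z,v)$ and $\omega^+(z,v)$ for $v\in V$ and $z\in V(M_v)$,
located at $z$.
\end{itemize}
A site has a bounded number of coordinates. For a set $A$ of sites,
$\omega|A$ is obtained by making all coordinates located outside $A$ zero.
A form is {\em proper} if $\omega^-(z,v)\le\omega^+(z,v)$ always, and
$\omega^-(z(e),v)\le\omega(e)\le\omega^+(z(e),v)$ for every edge $e$ at $v$.
Sums and restrictions of proper forms are proper. A form is {\em closed} if
the numbers $\omega(zz')$ sum to zero along every cycle of $M$. Its
{\em cost} is
\[
\ell(\omega)=\sum_{v\in V}\bigl(\omega^+(z_v,v)-\omega^-(z_v,v)\bigr).
\]
Fix a spanning tree of $M$. Let $\psi_\omega(z)$ be the sum of $\omega$
along the tree path from $z(e_0)$ to $z$, minus $\omega(e_0)$, and define a
function $\hat\omega$ on $E$ by
$\hat\omega(e)=\psi_\omega(z(e))+\omega(e)$. It depends linearly on
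$\omega$, does not involve $\omega^\pm$, and vanishes at $e_0$.

Let $X\subseteq E-\{e_0\}$ have indicator function $x$. For each surface
vertex $v$ fix, independently of $X$, an edge $e_v$ at $v$, or $e_v=e_0$ if
there is none. Put $x(z)=x(e_v)$ for the vertices $z$ of $C_v$ and for all
$z=z(v,\Delta)$. Define the form $\omega_X$ by
\begin{gather*}
\omega_X(zz')=x(z')-x(z),\qquad \omega_X(e)=x(e)-x(z(e)),\\
\omega_X^-(z,v)=\min_{e\ni v}x(e)-x(z),\qquad
\omega_X^+(z,v)=\max_{e\ni v}x(e)-x(z).
\end{gather*}
It is proper and closed, has entries in $\{-1,0,1\}$ and cost
$|\partial X|$, and $\hat\omega_X=x$.

The following linear functions of a form $\omega$ are its {\em tests}:
\begin{itemize}
\item[(T1)] the sum of $\omega$ along each facial walk of $M$;
\item[(T2)] $\omega^\pm(z,v)-\omega^\pm(z',v)-\omega(zz')$, for each
$v\in V$, edge $zz'$ of $M_v$ and sign;
\item[(T3)] the sums of $\omega$ along at most $b$ fixed cycles that,
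together with the facial walks, span the rational cycle space of $M$;
\item[(T4)] the cost; the value of $\hat\omega$ on each loose edge; the sum
of $\hat\omega$ over the other edges; and, for each apex, the sum of
$\hat\omega$ over the edges at that apex.
\end{itemize}
The vector of all test values is the {\em type} of $\omega$. The tests in
(T1) and (T2) are {\em local}, and the others are bounded in number. All
tests in (T1)--(T3) vanish on $\omega_X$.

A site $s$ {\em affects} a local test for $X$ if the test is non-zero on
$\omega_X|\{s\}$. Let $\kappa_X(A)$ be the number of local tests affected
for $X$ both by a site in $A$ and by a site outside $A$. Then at most
$\kappa_X(A)$ local tests are non-zero on $\omega_X|A$. Suppose that a
vertex $t$ of a branch-decomposition displays $X_1,X_2,X_3$, with
$e_0\in X_3$. We call $X_1$, $X_2$ and $X_1\cup X_2$ the {\em sets at $t$}.
We define $\kappa_t$ in the same way as $\kappa_X$, where now a site
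affects a test if it does so for some set at $t$. Thus
$\kappa_X\le\kappa_t$ for each set $X$ at $t$. Each of these functions is
the order function of a hypergraph whose edges are the sites and whose
vertices are the local tests.

\begin{lemma}\label{width}
There is a constant $w$ such that $\kappa_t$ has branch-width at most $w$
for every internal vertex $t$ of a frugal branch-decomposition of $\Gamma$.
\end{lemma}

\begin{proof}
Let $S$ and the colors be as in Section~\ref{sec:frugal}. The following
edges of $M$ are {\em live}: those with an end on a vortex cycle; the edges
of $C_v$ and the stems at $v$, for $v\in S$; and each edge
$z(u,\Delta)z(v,\Delta)$ in a flap, unless $u,v\notin S$ and the edges of
$\Gamma$ at $u$ and $v$ all have the same color. A flap with a live edge of
the last kind has an end in $S$, because it is connected. If $zz'$ is not
live, then for each set at $t$ the coordinate at $zz'$ vanishes, and so
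does every term of every test (T2) for $zz'$.

Let $B$ be the graph whose nodes are the vertices, edges and faces of $M$,
in which every edge is joined to its ends and every live edge to its
incident faces. It embeds in the same surface as $M$. Call an edge of $M$
{\em dead} if it is not live, and a vertex of $M$ dead if it is incident
with at most one live edge. Let $B'$ be obtained from $B$ by contracting
each component of the subgraph induced by the dead nodes. For a surface
vertex $v$ let $[v]$ be the face inside $C_v$ if $v\in S$, and otherwise
the node into which $C_v$ was contracted.

If $u,v$ are surface vertices of one flap, then $[u]$ and $[v]$ are at
bounded distance in $B'$. If they are joined within the flap by a path of
$I$ that avoids $S$, then $[u]=[v]$. So a path of $I$ between surface
vertices with $j$ vertices in $S$ gives a walk of length $O(j)$ in $B'$.
For a rim vertex $v$, the node $[v]$ is at bounded distance from the face
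of its vortex cycle. Every live edge is at bounded distance from such a
face, or from some $[v]$ where $v$ is in $S$ or in a flap with an end in
$S$. By Theorem~\ref{dominate}, the live edges and their neighbors in $B'$
are covered by a bounded number of balls of bounded radius. Each component
of the subgraph induced by these balls has bounded radius and bounded
genus, and hence bounded tree-width~\cite{Epp}.

Let $B''$ be the subgraph of $B$ that joins the live edges to their ends
and faces. Apart from nodes of degree one it is contained in the subgraph
just considered, so it has a tree-decomposition of bounded width. In each
bag replace a face by its test, a live edge by all its tests (T2) and the
tests of its faces, and a vertex of $M$ by the tests it affects. This gives
a tree-decomposition of bounded width of the hypergraph of $\kappa_t$,
ignoring tests that are not affected. Bounded branch-width
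follows~\cite[(5.1)]{GM10}.
\end{proof}

We now fix the constants
\[
r=601,\qquad K=3rw,\qquad C=10r^2,\qquad D=8b^3,\qquad k_1=600b+2(CK+b),
\]
and an integer $k\ge k_1$. A form is {\em sparse} if at most $K$ of its
local tests are non-zero. A function $c:E\to\mathbb Z$ is {\em short} if
all its level sets $\{c\ge j\}$ have order at most $k$. The next two lemmas
give sufficient conditions for shortness.

\begin{lemma}\label{lens}
Let a closed form $\omega$ be a signed sum of at most $C$ proper sparse
forms whose costs add up to at most $k/2$. Then $\hat\omega$ is short.
\end{lemma}

\begin{proof}
For all but at most $k/2+CK$ vertices $v\in V$, every term $\rho$ has
$\rho^+(z_v,v)=\rho^-(z_v,v)$ and vanishes on all tests (T2) for $v$. Then
$\rho^+(z,v)=\rho^-(z,v)$ throughout $M_v$, and so
$\rho(e)=\rho^-(z(e),v)$ for every edge $e$ at $v$. For two such edges
$e,e'$, the sum of $\rho$ along a path of $M_v$ from $z(e)$ to $z(e')$ is
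therefore $\rho(e)-\rho(e')$. The same holds for $\omega$, and since
$\omega$ is closed, $\hat\omega(e)=\hat\omega(e')$. Thus every level set
has order at most $k/2+CK+b\le k$.
\end{proof}

\begin{lemma}\label{gap}
Let $X\subseteq E-\{e_0\}$ have order at most $k$. There is a rational
polynomial $p_X$ of degree at most $D$ in the coordinates of a form such
that $p_X(\omega_X)\ne0$, and $\hat\omega$ is short for every proper form
$\omega$ that has the type of $\omega_X$ and satisfies $p_X(\omega)\ne0$.
\end{lemma}

\begin{proof}
Let $n=|\partial X|$. For $v\in V$ let
$a_v^\pm=\psi_\omega(z_v)+\omega^\pm(z_v,v)$; these are linear in $\omega$.
By interpolation there are polynomials $\theta_j$ of degree at most $4b$
with $\theta_j(x,y)=[x<j\le y]$ for all integers $x,y\in[-b,b]$. Put
\[
p_X(\omega)=\prod_{-b<j\le b}\ \prod_{\max(0,n-b)<s<n}
 \Bigl(\sum_{v\in V}\theta_j(a_v^-,a_v^+)-s\Bigr).
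\]
For $\omega_X$ the inner sum is $n$ if $j=1$ and $0$ otherwise. Hence
$p_X(\omega_X)\ne0$.

Let $\omega$ be proper and of the same type. By (T1)--(T3) we have
$a_v^-\le\hat\omega(e)\le a_v^+$ for every edge $e$ at $v$. Let $n_j$ be
the number of $v\in V$ with $a_v^-<j\le a_v^+$. Then
$\sum_jn_j=\ell(\omega)=n$, and $\{\hat\omega\ge j\}$ has order at most
$n_j+b$. Suppose that this order exceeds $k$ for some $j$. Then
$n_j>k-b\ge\max(0,n-b)$, so at most $b$ of the numbers $n_i$ are non-zero.
By (L1) the union of the intervals $[a_v^-,a_v^+]$ is an interval
containing $0$, and its length is the number of non-zero $n_i$. So it lies
in $[-b,b]$. If $n_j<n$, it follows that $p_X(\omega)=0$.

If $n_j=n$, then that interval is $[-1,0]$ or $[0,1]$. Since $n>0$, the set
$X$ has an edge that is not loose, so by (T4) the interval is $[0,1]$ and
$\hat\omega$ is the indicator function of a set $Y$. Again by (T4), each
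apex is incident with equally many edges of $X$ and of $Y$. As
$|\partial Y|\le n$, we obtain $\lambda(Y)\le\lambda(X)\le k$, a
contradiction.
\end{proof}

A {\em triple} consists of three proper sparse forms
$(\rho^1,\rho^2,\rho^3)$ such that $\rho^1+\rho^2-\rho^3$ vanishes on the
coordinates indexed by edges of $M$ and by members of $E$. In particular,
$\hat\rho^1+\hat\rho^2=\hat\rho^3$. Its type consists of the three types.
Let $\PP_1$ be the set of triples that are supported on one site and have
entries in $\{-1,0,1\}$. For $s>1$ let $\PP_s$ be the set of triples that
are sums of a member of $\PP_i$ and a member of $\PP_{s-i}$ for some $i$.
Let $\PP$ be the union of the $\PP_s$ with $s$ at most the number of sites.

\begin{lemma}\label{represent}
For every constant $d$ one can list in polynomial time a set
$\PP'\subseteq\PP$ such that for every $\pi\in\PP$ and every rational
polynomial $p$ of degree at most $d$ with $p(\pi)\ne0$, some $\pi'\in\PP'$
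of the same type has $p(\pi')\ne0$.
\end{lemma}

\begin{proof}
On a member of $\PP$ all tests have polynomially bounded values, and only a
bounded number are non-zero. So there are polynomially many types. We find
a list $\PP'_s$ with the stated property for $\PP_s$ by induction, starting
from $\PP'_1=\PP_1$. Form all triples that are sums of a member of $\PP'_i$
and a member of $\PP'_{s-i}$ for some $i$. This list has the property,
because in $\pi=\pi_1+\pi_2$ we can replace first $\pi_1$ and then $\pi_2$
while keeping the type and keeping $p$ non-zero. Now map each triple in the
list to the vector of its monomials of degree at most $d$. For each type
retain only a set of triples whose vectors are a basis for the span of the
vectors of that type. Since $p$ is a linear function of the monomials, the
property is preserved. The size of the list is then at most the number of
types times the number of monomials.
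\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bound}\label{sec:lower}

We show that a tangle of a suitable small family forces large
branch-width, first for hypergraphs with a layout.

\begin{thm}\label{local}
For every $b$ there is a polynomial-time algorithm that, given a hypergraph
$\Gamma$ with a $b$-layout and an integer $k\ge k_1$, lists a $k$-family
$\F$ such that if $\F$ has a tangle, then $\bw(\Gamma)>k$.
\end{thm}

\begin{proof}
We may assume that $|E|\ge4$, since otherwise no family has a tangle. We
root every branch-decomposition of the set of sites by subdividing an edge,
and identify each of its nodes with the set of sites below it. Call the
sets $\{e\}$ with $e\ne e_0$ and the set $E-\{e_0\}$ {\em extreme}. For
extreme $X$ the function $\kappa_X$ has a branch-decomposition $T_X$ of
width at most $w$ by Lemma~\ref{width}, and we find one in polynomial
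time~\cite{OS}.

Let $\PP'$ be given by Lemma~\ref{represent} for $d=(2r+2)D$. Let $\RR$
consist of all forms occurring in $\PP_1\cup\PP'$, and of the forms
$\omega_X|U$ for extreme $X$ and nodes $U$ of $T_X$. All these forms are
proper and sparse. Let $\KK$ be the set of short functions $\hat\omega$,
where $\omega$ is a signed sum of at most $C$ members of $\RR$. Let $\F$
consist of the level sets of the members of $\KK$, the singletons, and
their complements. This family can be listed in polynomial time. Suppose
for a contradiction that $\F$ has a tangle $\T$ and that
$\bw(\Gamma)\le k$. Let $T$ be a frugal branch-decomposition of $\Gamma$.

For $c\in\KK$ let $f(c)$ be the largest $j$ with $\{c\ge j\}\notin\T$.
Then $\{c\ge f(c)\}$ and $\{c\le f(c)\}$ are complements of members of
$\T$, and any three such complements intersect. If $c_1+c_2=c_3$ in $\KK$,
then an edge in $\{c_1\ge f(c_1)\}\cap\{c_2\ge f(c_2)\}\cap\{c_3\le f(c_3)\}$
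shows that $f(c_1)+f(c_2)\le f(c_3)$. The reverse inequality is similar.
Thus
\begin{equation}\label{add}
f(c_1)+f(c_2)=f(c_1+c_2)\quad\text{whenever }c_1,c_2,c_1+c_2\in\KK.
\end{equation}
We write $f(\omega)$ for $f(\hat\omega)$. A {\em lens} is a signed sum of
members of $\RR$ that satisfies the hypothesis of Lemma~\ref{lens}. Suppose
that lenses $\eta_i$ satisfy $\sum\pm\hat\eta_i=0$, and that together they
have at most $C$ terms, of total cost at most $k/2$. Then all partial sums
are lenses, and $\sum\pm f(\eta_i)=0$ by~\eqref{add}. We use this rule
without further comment. In each use the total cost is at most $12k/100$
and there are at most $C$ terms.

The forms $\omega_X$ of the sets displayed by $T$ need not be available in
$\RR$. Our task is to define a substitute $g(X)$ for $f(\omega_X)$.

Let $X$ be a set at an internal vertex of $T$. If $X$ is not extreme, fix a
branch-decomposition $T_X$ of $\kappa_X$ of width at most $w$. Call a set
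$A$ of sites {\em tame} for $X$ if $\kappa_X(A)\le2rw$ and
$\ell(\omega_X|A)\le k/100$. In that case $\kappa_X(A\cap U)\le K$ for
every node $U$ of $T_X$. By induction on $U$ the triple $(\rho,0,\rho)$
with $\rho=\omega_X|(A\cap U)$ is in $\PP$, and so the type of $\rho$
occurs in $\RR$. Choose one member of $\RR$ of each type that occurs,
choosing $0$ for the zero type. For a set $A'$ of sites let $Q(A')=Q_X(A')$
be the chosen form with the type of $\omega_X|A'$, when there is one. For
tame $A$ define lenses
\[
\delta_U(A)=\begin{cases}
\omega_X|(A\cap U)-Q(A\cap U)&\text{if $U$ is a leaf of $T_X$},\\
Q(A\cap U')+Q(A\cap U'')-Q(A\cap U)&\text{if $U$ has children $U',U''$},
\end{cases}
\]
and put $F(A)=F_X(A)=\sum_Uf(\delta_U(A))$. These lenses add up to
$\omega_X|A-Q(A)$, and $F(A)$ stands in for the value of $f$ on that form.
If $|A|\le1$, then indeed $F(A)=f(\omega_X|A-Q(A))$.

\medskip\noindent
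(1) {\em If a tame set $A$ is partitioned into at most $r$ tame sets $A_j$,
then}
\[
F(A)=\sum_jF(A_j)+f\Bigl(\sum_jQ(A_j)-Q(A)\Bigr).
\]

Put $\epsilon_U=\sum_jQ(A_j\cap U)-Q(A\cap U)$. Then
$\delta_U(A)-\sum_j\delta_U(A_j)$ equals $\epsilon_U$ at a leaf and
$\epsilon_U-\epsilon_{U'}-\epsilon_{U''}$ elsewhere. Apply $f$ and sum over
$U$. The sum telescopes, and this proves (1).

\medskip
Let $t$ be an internal vertex of $T$, let $X^1$, $X^2$ and
$X^3=X^1\cup X^2$ be the sets at $t$, and write $\omega^i,Q^i,F^i$ for
$\omega_{X^i},Q_{X^i},F_{X^i}$. Take a branch-decomposition $T_t$ of
$\kappa_t$ of width at most $w$. Give a site $s$ the weight
$\sum_i\ell(\omega^i|\{s\})$, which is at most $3b\le k/200$. The total
weight is at most $3k$. Repeatedly take a lowest node of $T_t$ whose
remaining sites weigh at least $k/200$, and remove those sites. This
happens at most $600$ times. Including what is left, we obtain a partition
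of the sites into possibly empty sets $A_1,\dots,A_r$, each of weight at
most $k/100$ and with $\kappa_t(A_j)\le rw$. For every node $U$ of $T_t$
the set $A_j\cap U$ is tame for all three $X^i$. By induction along $T_t$
the triple $(\omega^1|A_j,\omega^2|A_j,\omega^3|A_j)$ is in $\PP$.

The product of the $p_{X^i}(\omega^i)$ is non-zero. Using
Lemma~\ref{represent} for $j=1,\dots,r$ in turn, we replace the $j$th
triple by a triple $(\rho^1_j,\rho^2_j,\rho^3_j)\in\PP'$ of the same type,
so that
\begin{equation}\label{hybrid}
p_{X^i}\Bigl(\sum_{j\le m}\rho^i_j+\sum_{j>m}\omega^i|A_j\Bigr)\ne0
\qquad(i=1,2,3;\ 0\le m\le r).
\end{equation}
By Lemma~\ref{gap} the function of $\sum_j\rho^i_j$ is in $\KK$. Define
\[
g_t(X^i)=f\Bigl(\sum_j\rho^i_j\Bigr)
 +\sum_j\Bigl(F^i(A_j)+f\bigl(Q^i(A_j)-\rho^i_j\bigr)\Bigr).
\]

\medskip\noindent
(2) {\em $g_t(X^1)+g_t(X^2)=g_t(X^3)$.}

\medskip
For $A=A_j\cap U$, where $U$ is a node of $T_t$, let
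$\eta(A)=Q^1(A)+Q^2(A)-Q^3(A)$. The tests (T1) and (T3) have the same
values on $\eta(A)$ as on $(\omega^1+\omega^2-\omega^3)|A$, namely zero. So
$\eta(A)$ is a lens. The quantity
\[
F^1(A)+F^2(A)-F^3(A)+f(\eta(A))
\]
vanishes when $|A|\le1$, because the function of
$(\omega^1+\omega^2-\omega^3)|A$ is zero. By (1), its value at $U$ is the
sum of its values at the children of $U$. Hence it vanishes for $A=A_j$.
Since $\hat\rho^1_j+\hat\rho^2_j=\hat\rho^3_j$, the three terms
$f(Q^i(A_j)-\rho^i_j)$, taken with signs $+,+,-$, add up to
$f(\eta(A_j))$. For the same reason the three terms $f(\sum_j\rho_j^i)$
cancel by~\eqref{add}. This proves (2).

\medskip\noindent
(3) {\em If $X$ is a set at both $t$ and $t'$, then $g_t(X)=g_{t'}(X)$.}

\medskip
Let $A_j,\rho_j$ be the sets and forms used for $X$ at $t$, and
$A'_l,\rho'_l$ those used at $t'$. Each $A_{jl}=A_j\cap A'_l$ is tame for
$X$. Write the $2r+2$ forms for $X$ that occur in~\eqref{hybrid}, at $t$
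and at $t'$, in terms of the $\rho_j$, the $\rho'_l$ and the
$\omega_X|A_{jl}$. The product of their values under $p_X$ is non-zero, and
has degree at most $(2r+2)D$ in each $\omega_X|A_{jl}$. By
Lemma~\ref{represent} we may replace the $\omega_X|A_{jl}$, one at a time,
by forms $\pi_{jl}\in\RR$ of the same types, keeping the product non-zero.
By Lemma~\ref{gap} the functions of all the forms
\[
\sum_{j\le m}\rho_j+\sum_{j>m}\sum_l\pi_{jl}\qquad(0\le m\le r)
\]
are in $\KK$. Consecutive ones differ by a lens, so by~\eqref{add}
\[
f\Bigl(\sum_j\rho_j\Bigr)=f\Bigl(\sum_{j,l}\pi_{jl}\Bigr)
 +\sum_jf\Bigl(\rho_j-\sum_l\pi_{jl}\Bigr).
\]
Substitute this in the definition of $g_t(X)$, and apply (1) to the
partition of $A_j$ into the $A_{jl}$. We obtain
\[
g_t(X)=f\Bigl(\sum_{j,l}\pi_{jl}\Bigr)
 +\sum_{j,l}\Bigl(F(A_{jl})+f\bigl(Q(A_{jl})-\pi_{jl}\bigr)\Bigr).
\]
The same calculation at $t'$ gives the same expression. This proves (3).

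\medskip\noindent
(4) {\em If a set $X$ at $t$ is extreme, then $g_t(X)=f(\omega_X)$.}

\medskip
Here $\ell(\omega_X)\le b$, so the set $A$ of all sites is tame, and
$\omega_X$, $Q(A)$ and $\sum_j\rho_j$ are lenses. By (1) we have
$g_t(X)=F(A)+f(Q(A))$. For every node $U$ of $T_X$ the form
$\zeta_U=\omega_X|U-Q(U)$ is a lens, by the definition of $\RR$. The lens
$\delta_U(A)$ equals $\zeta_U$ at a leaf and
$\zeta_U-\zeta_{U'}-\zeta_{U''}$ elsewhere. Thus $F(A)=f(\omega_X-Q(A))$,
which proves (4).

\medskip
By (3) we may write $g$ for $g_t$. By (2), $g(E-\{e_0\})$ is the sum of
$g(\{e\})$ over all $e\ne e_0$. But $\T$ contains every singleton, so (4)
gives $g(\{e\})=0$ and $g(E-\{e_0\})=1$, a contradiction.
\end{proof}

To pass to graphs we use two known results. The first is the structure
theorem of Robertson and Seymour~\cite{GM16}, in the form
of~\cite[Theorem~4]{DKMW}. Polynomial-time constructions are given
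in~\cite{GKR,GSW}. They recurse into the cells and vortex bags of a local
near-embedding, and this is what yields (ii). In a tree-decomposition with
parts $V_t$, the {\em torso} at $t$ is obtained from $G[V_t]$ by making
$V_t\cap V_{t'}$ a clique for every neighbor $t'$ of $t$.

\begin{thm}\label{structure}
For every graph $H$ there is $h\ge3$ such that, given a graph $G$ with no
$H$ minor, one can find in polynomial time a tree-decomposition of $G$ and
the following for each part $V_t$.
\begin{itemize}
\item[(i)] A set $A_t\subseteq V_t$ of size at most $h$, and an expression
of the torso minus $A_t$ as the union of a graph $G_t$, embedded in a
surface of Euler genus at most $h$, and at most $h$ pairwise disjoint
further graphs. Each of these is assigned a closed disk whose interior
avoids $G_t$ and the other disks. It meets $G_t$ in the vertices
$u_1,\dots,u_m$ lying in order on the boundary of that disk, and has a
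path-decomposition $\beta_1,\dots,\beta_m$ with $u_i\in\beta_i$ and
$|\beta_i|\le h$.
\item[(ii)] For each neighbor $t'$ of $t$, the set $(V_t\cap V_{t'})-A_t$
is empty, or lies in some $\beta_i$, or is the vertex-set of a vertex, an
edge or a facial triangle of $G_t$.
\end{itemize}
\end{thm}

By moving each further graph with $m\le3$ into $A_t$ and increasing $h$, we
may assume that always $m\ge4$. Then no triangular face contains one of the
disks.

A set $P$ of edges is {\em titanic}~\cite{GM10} if in every partition of
$P$ into three possibly empty sets, one has order at least $\lambda(P)$.
The first statement below is~\cite[Lemma~2.1]{GGRW}. Both are proved for
arbitrary symmetric submodular functions in~\cite[Sections~2 and~3]{KO}.

\begin{thm}\label{titanic}
If a hypergraph has branch-width at most $k$ and $P$ is a titanic set of
order at most $k$, then merging $P$ into one edge leaves the branch-width
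at most $k$. For a set of bounded order one can in polynomial time either
confirm that it is titanic or find a partition showing that it is not.
\end{thm}

By repeated splitting, a set of bounded order $j$ can therefore be
partitioned in polynomial time into at most $3^j$ titanic sets, each of
order at most $j$.

\begin{proof}[Proof of Theorem~\ref{family}]
We may assume that $G$ has no isolated vertices. Apply
Theorem~\ref{structure}. A {\em bridge at $t$} is a single edge with both
ends in $V_t$, or the set of edges incident with a component of
$G\setminus V_t$. For a component $N$ of $G\setminus A_t$ let $E_N$ be the
set of edges with an end in $N$. It is a union of bridges at $t$.

For every $t$ and every such $N$ that meets $V_t$ we construct a hypergraph
$\Gamma_{t,N}$. Assign each bridge in $E_N$ to a bag, vertex, edge or
facial triangle that contains its vertices in $V_t-A_t$. The bridges
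assigned to a bag form a vortex block. The bridges assigned to a vertex,
edge or triangle are grouped into the components that they form after
$A_t$ is deleted, and each component is a flap. The flaps can be given
disks next to the vertex, along the edge or inside the triangle. The loose
block is $E(G)-E_N$. Every block has order at most $2h$. Partition it into
at most $3^{2h}$ titanic sets, and make each of these sets $P$ an edge of
$\Gamma_{t,N}$. Its ends are the vertices incident with both $P$ and
$E(G)-P$, and the vertices of $V_t\cap V(N)$ incident with $P$. The orders
of unions of these sets are the same in $\Gamma_{t,N}$ as in $G$.

The apices are the vertices of $A_t$ and the ends of loose edges; none of
them is in $N$. Keep only vertices of $N$ in the surface and in the bags,
replacing any other rim vertex by a new isolated vertex. Add to each bag
the non-apex ends of its block. The result is a $b$-layout, where $b$
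depends only on $H$. Let $k_0$ be the larger of $2h$ and the corresponding
$k_1$.

For a neighbor $t'$ of $t$ let $E_{tt'}$ be the set of edges with an end
that is not in $V_t$ and lies in a part on the same side of $tt'$ as $t'$.
Let $\F$ consist of the following sets and their complements:
\begin{itemize}
\item the families of Theorem~\ref{local} for all $\Gamma_{t,N}$, read as
families of subsets of $E(G)$;
\item $\emptyset$, the singletons, the sets $E_{tt'}$, the bridges, and all
sets $E_N$;
\item for each flap or vortex block, the initial unions in some ordering of
its bridges;
\item for each $t$, the initial unions in some ordering of the sets $E_N$
and the single edges inside $A_t$.
\end{itemize}
The sets after the first item have order at most $2h$, so $\F$ is a
$k$-family. If $\bw(G)>k$, then $\F$ has a tangle by~\cite{GM10}, or by
Theorem~\ref{construct} below.

Conversely, let $\T$ be a tangle of $\F$. A member of $\F$ contained in the
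union of two members of $\T$ is in $\T$. Since $E_{tt'}$ and $E_{t't}$ are
disjoint, one of them is in $\T$. Hence there is $t$ such that
$E_{tt'}\in\T$ for all neighbors $t'$, and then all bridges at $t$ are in
$\T$. By the initial unions in the last item, some $E_N$ is not in $\T$.
It is not a bridge, so $N$ meets $V_t$. Now $E(G)-E_N\in\T$, and the other
blocks are in $\T$ by their initial unions. Thus every edge of
$\Gamma_{t,N}$ is a member of $\T$, and $\T$ induces a tangle of the family
for $\Gamma_{t,N}$. By Theorem~\ref{local} we have $\bw(\Gamma_{t,N})>k$,
and so $\bw(G)>k$ by Theorem~\ref{titanic}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper bound}\label{sec:upper}

It remains to find a branch-decomposition when the family has no tangle.
This step needs no excluded minor.

\begin{thm}\label{construct}
Given a graph $G$ with at least two edges and a $k$-family $\F$, one can
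find either a tangle of $\F$ or a branch-decomposition of $G$ of width at
most $k$, in time polynomial in the sizes of $G$ and $\F$.
\end{thm}

\begin{proof}
Call a set {\em short} if it has order at most $k$. Say that $X$
{\em claims} $P$ if $\lambda(X\cap P)\ge\lambda(P)$. A set $P$ is
{\em solid} if, whenever three members of $\F$ have union $E$, one of them
claims $P$. This can be tested directly, and singletons are solid. We solve
a more general problem, in which $E$ is partitioned into short solid sets
called {\em atoms}, and the leaves of the decomposition are to be the atoms.
Apart from members of $\F$, the sets named below are unions of atoms. Such
a set is {\em composite} if it contains at least two atoms. A union of
atoms of least order between two given ones is found by a minimum cut
computation.

Every atom is claimed by $X$ or by $E-X$, for each $X\in\F$. A
{\em rounding} of $X$ is a set $X'$ such that $X$ claims the atoms in $X'$
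and $E-X$ claims the others. Let $X^*$ be the largest rounding. Adding or
removing one atom at a time and using~\eqref{sub} and~\eqref{posi}, we get
\begin{equation}\label{round}
\lambda(A\cap X')\le\lambda(A\cap X)
\quad\text{for every union of atoms $A$.}
\end{equation}
In particular, roundings are short. If $X$ claims a solid set $Q$, then
$X^*\cup Q$ is a rounding for the partition in which $Q$ is one atom.

\medskip\noindent
(1) {\em If we find two disjoint short solid composite sets $P,Q$, then the
problem divides into two smaller ones.}

\medskip
Let $Y$ have least order with $P\subseteq Y\subseteq E-Q$. It is short. If
$X\in\F$ claims $P$, then
$\lambda(Y)\le\lambda(Y\cap(X^*\cup P))\le\lambda(Y\cap X)$
by~\eqref{round}. So $Y$ is solid, and similarly so is $E-Y$. Solve the
problem with $Y$ made into one atom, and the problem with $E-Y$ made into
one atom. Either gives a tangle of $\F$, or we get two decompositions,
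which we join at the leaves $Y$ and $E-Y$. This proves (1).

The number of atoms minus two is additive under this division and stays
positive, so only $O(|E|)$ problems arise. We may therefore assume that the
computation below never finds such a pair $P,Q$.

\medskip\noindent
(2) {\em If $A$ is not solid, we can find short sets $Y_1,Y_2,Y_3$ with
union $E$ and $\lambda(A\cap Y_i)<\lambda(A)$ for all $i$. We may require
either that $Y_1$ contains a given solid set disjoint from $A$, or that the
sets $A\cap Y_i$ are pairwise disjoint.}

\medskip
Round three members of $\F$ which show that $A$ is not solid. The first
option follows from the remark after~\eqref{round}. For the second we treat
each pair, say $Y_1,Y_2$, in turn. If
$\lambda((A\cap Y_2)-Y_1)\ge\lambda(A)$, then by~\eqref{posi} removing
$A\cap Y_2$ from $Y_1$ decreases both $\lambda(Y_1)$ and
$\lambda(A\cap Y_1)$. The same holds with the indices exchanged. If neither
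case applies, replace $Y_1$ by $Y_1-Y_2$ or $Y_2$ by $Y_2-Y_1$; one of
these is short by~\eqref{posi}. This proves (2).

\medskip
A {\em hierarchy} is a rooted binary tree of short sets in which every
non-leaf is the disjoint union of its two children. Empty sets are always
pruned. A set is {\em small} once we have found a hierarchy whose leaves
are atoms and whose root contains the set; the empty set is small. If $E$
is small, we are done.

\medskip\noindent
(3) {\em Given hierarchies with roots $B_1,B_2$ and a short set
$Y\subseteq B_1\cup B_2$, we can find a hierarchy with root between $Y$ and
$B_1\cup B_2$. Its leaves are subsets of distinct old leaves and have no
greater order. In particular, a short set covered by two small sets is
small, and if three short small sets have union $E$, then $E$ is small.}

\medskip
Let $B$ have least order between $B_1-B_2$ and $B_1$. Then
$\lambda(U\cap B)\le\lambda(U)$ for $U\subseteq B_1$ by~\eqref{sub}, and
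$\lambda(U-B)\le\lambda(U)$ for $U\subseteq B_2$ by~\eqref{posi}. So we may
restrict the two hierarchies to the disjoint sets $B$ and $B_2-B$. Let $Y'$
have least order between $Y$ and $B_1\cup B_2$. It is short, and
by~\eqref{sub} restricting both hierarchies to $Y'$ increases no order.
Join them under the root $Y'$. For the last assertion, note that the
complement of one of the three sets is small. This proves (3).

\medskip\noindent
(4) {\em If $Q$ is short, solid and composite, we can show in polynomial
time that $E-Q$ is small.}

\medskip
We maintain a hierarchy with root $E-Q$, initially a single node. Let $L$
be a composite leaf of largest order, and let $A$ have least order between
$L$ and $E-Q$. By our assumption $A$ is not solid. Take $Y_1,Y_2,Y_3$ as in
(2), with $Q\subseteq Y_1$. The choice of $A$ gives
$\lambda(Y_1-A)\ge\lambda(A)$, so $A-Y_1$ is short by~\eqref{posi}. Apply
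(3) to $A\cap Y_2$ and $A\cap Y_3$ with $Y=A-Y_1$, and then to the result
and $A\cap Y_1$ with $Y=A$. This gives a hierarchy with root $A$ whose
leaves have order less than $\lambda(L)$. Substitute it for $L$, applying
(3) at each ancestor of $L$ in turn. There are now fewer composite leaves
of order $\lambda(L)$, and none of larger order. Since a hierarchy has at
most $|E|$ leaves, all leaves are atoms after polynomially many rounds.
This proves (4).

\medskip
To {\em shatter} a short set, we repeatedly replace a non-solid set $A$ by
the three disjoint sets $A\cap Y_i$ of (2). They are proper subsets of $A$,
so there are at most $|E|$ steps. If a solid composite set appears, then
the complement of the original set is small by (4). Otherwise only atoms
remain, and we call the original set {\em dust}.

\medskip\noindent
(5) {\em If a short set and its complement are both dust, we can show in
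polynomial time that $E$ is small.}

\medskip
We keep a list of at most three dust sets such that if they are small, then
so is $E$. We go through the sets in their shatterings from the bottom up.
Consider a set $A$ whose parts $A\cap Y_i$ are already small. If some
$A-Y_i$ is short, then $A$ is small by two applications of (3). Otherwise
$\lambda(Y_i-A)<\lambda(A)$ for all $i$ by~\eqref{posi}, and we shatter the
three sets $Y_i-A$. If one is not dust, then its complement is small, and
so is $A$. If all three are dust, they become the new list. This is
legitimate, since if they are small, then so are the $Y_i$, and hence $E$.
The largest order in the list decreases each time it is replaced. This
proves (5).

\medskip
Finally, shatter $X^*$ and $E-X^*$ for every $X\in\F$. By (5) we may assume
that one of the two is not dust, and so the other is small. They are
roundings of $X$ and $E-X$. If some rounding of a member of $\F$ is small,
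then so is its largest rounding, by (3), because we can add the missing
atoms one at a time and every intermediate set is a rounding. Likewise
$\{e\}^*$ is small, because the least rounding of $\{e\}$ is empty or an
atom. Let $\T$ consist of the $X\in\F$ for which $X^*$ has been shown to be
small. If three members of $\T$ have union $E$, then so do their largest
roundings, since the atoms are solid, and $E$ is small by (3). Otherwise
$\T$ is a tangle of $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $k_0$ be as in Theorem~\ref{family}. For each $k<k_0$ the algorithm of
Bodlaender and Thilikos~\cite{BT} finds a branch-decomposition of width at
most $k$ if there is one. If there is none, then for $k=k_0,k_0+1,\dots$ we
apply Theorem~\ref{construct} to the family given by Theorem~\ref{family}.
Whenever a tangle is returned we know that $\bw(G)>k$. So a
branch-decomposition is returned after at most $|V(G)|$ rounds, and the
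first one has minimum width.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Graphs with an excluded topological minor}\label{sec:top}

Bonnet~\cite{Bon} proved that branch-width is NP-hard, even to approximate
within a constant factor, on cubic graphs. Together with
Theorem~\ref{main} this settles the problem for every excluded topological
minor.

\begin{cor}
Let $H$ be a graph. On graphs containing no subdivision of $H$,
branch-width is computable in polynomial time if $H$ has maximum degree at
most three, and is NP-hard otherwise.
\end{cor}

\begin{proof}
In the first case a graph contains a subdivision of $H$ if and only if it
has an $H$ minor. In the second case no cubic graph contains a subdivision
of $H$.
\end{proof}

Theorem~\ref{main} also bears on the minor-minimal graphs studied
in~\cite{IT}. In any proper minor-closed class we can decide in polynomial
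time whether a graph is minor-minimal of branch-width $k$, with $k$ part of
the input, by trying all single deletions and contractions. In the same way
we can find such a minor in any graph of the class that has branch-width
$k$.

The degree of the polynomial in Theorem~\ref{main} depends on $H$ and is
very large. We do not know whether it can be made independent of $H$.
Lemma~\ref{gap} relies on the apices contributing only a bounded amount to
each order, so the proof does not cover weighted branch-width or
carving-width.

\end{document}
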